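\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\title[Periodic Lorentz gas with screened Coulomb potential]{The linear Boltzmann equation for the periodic Lorentz gas with screened Coulomb potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For hard spheres placed on a lattice, the Boltzmann--Grad limit of the Lorentz gas does not satisfy the linear Boltzmann equation. We determine the limit for a class of potentials of infinite range which contains the untruncated Yukawa potential $e^{-r}/r$. For every lattice in dimension two or three and every initial density, the limit \emph{is} the linear Boltzmann equation without angular cutoff,
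\[
\partial_tf+v\cdot\nabla_xf=|v|\int_{v^\perp}\big(f(v')-f(v)\big)\dd b .
\]
The dynamics is Hamiltonian and only the initial point is random. The proof treats the tail of a potential of scale $\eps$ as a nearly hard sphere of radius of order $\eps\log(1/\eps)$, whose grazing collisions erase the memory of the lattice. For the planar inverse power potentials $r^{-1/s}$, $0<s<\frac12$, we show that the equation fails, because a positive fraction of the particles is channeled forever.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The periodic Lorentz gas and notations.}
Let $d\in\{2,3\}$, $m=d-1$, and let $\cL\subset\R^d$ be a lattice of covolume one. We consider the Newton equation
\begin{equation}\label{newton}
\ddot x=-\nabla W_\eps(x),\qquad W_\eps(x)=\sum_{c\in\cL}U\Big(\frac{|x-c|}{\eps}\Big),
\end{equation}
in the Boltzmann--Grad variables
\[
X^\eps(t)=\eps^{m}x(\eps^{-m}t),\qquad V^\eps(t)=\dot x(\eps^{-m}t).
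\]
The potential is repulsive: $U>0$ and $U'<0$ on $(0,\infty)$, and $U(0+)=\infty$. We call it \emph{screened} if it also extends holomorphically to a sector around the positive axis in which
\begin{equation}\label{screened}
U(r)\sim a_0\,r^{-a_1}e^{-r}\quad\text{as }|r|\to\infty,\qquad a_0>0,\ a_1\in\R.
\end{equation}
Examples are $e^{-r}/r$, its planar analogue $K_0(r)$, and (after a choice of the unit of length) finite positive sums of Yukawa potentials.

A particle that meets one scatterer with velocity $v$ and impact vector $b\in v^\perp$ leaves with velocity $v'=\cos\theta\,v+|v|\sin\theta\,b/|b|$. If $r_0$ is the distance of closest approach, then
\begin{equation}\label{angle}
\theta=\pi-2y\int_0^1\frac{\dd z}{\sqrt{1-y^2z^2-2|v|^{-2}U(r_0/z)}},\qquad y=\frac{|b|}{r_0}.
\end{equation}
The associated linear Boltzmann equation is
\begin{equation}\label{LB}
\partial_tf+v\cdot\nabla_xf=Qf,\qquad Qf(v)=|v|\int_{v^\perp}\big(f(v')-f(v)\big)\dd b .
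\end{equation}
The total cross section is infinite, but $\int\theta\dd b<\infty$. We write $(X,V)$ for the Markov process with generator $v\cdot\nabla_x+Q$. Its law at time $t$ solves \eqref{LB}.

For Poisson distributed scatterers of finite range, the linear Boltzmann equation was derived by Gallavotti \cite{Gal}, Spohn \cite{Spo} and Boldrighini--Bunimovich--Sinai \cite{BBS}. It also holds for randomly diluted lattices \cite{CPR}. For hard spheres on a perfect lattice, Golse \cite{Gol}, building on \cite{BGW}, proved that it fails. The correct limit, found by Caglioti--Golse \cite{CG} and Marklof--Str\"ombergsson \cite{MS10,MS11a}, is Markovian only on an enlarged phase space. This theory now covers compactly supported potentials \cite{MS24} and polyhedra \cite{LM}.

For potentials of infinite range, the validity of kinetic equations is a long-standing problem; see \cite{NSV} and the introduction of \cite{DN}. The results of Desvillettes--Pulvirenti \cite{DP}, Ayi \cite{Ayi} and Egginton--Theil \cite{ET} all use a random background, and the recent long-time derivation \cite{DJW} of the nonlinear equation concerns short-range potentials. To our knowledge, the Boltzmann--Grad limit of \eqref{newton} has not been determined for any potential of infinite range.

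\subsection{Main results}
One might expect an exponentially small tail to leave the conclusion of \cite{Gol,MS11a} unchanged. The first theorem shows that the opposite is true.

\begin{thm}\label{main}
Let $d\in\{2,3\}$, let $\cL$ be any lattice of covolume one, and let $U$ be screened. Suppose that $(X^\eps(0),V^\eps(0))$ has a fixed probability density $f_{\rm in}\in L^1(\R^{2d})$. Then, as $\eps\to0$, the finite-dimensional distributions of $(X^\eps,V^\eps)$ converge to those of $(X,V)$, and $X^\eps\to X$ in law in $C([0,T];\R^d)$ for every $T$. In particular, for each $t\ge0$, the solution $f^\eps(t)$ of the Liouville equation converges weakly to the solution $f(t)$ of \eqref{LB} with datum $f_{\rm in}$.
\end{thm}

\begin{rmk}[The tail cannot be truncated]
For a compactly supported potential covered by \cite{MS24}, the limit retains a memory of the lattice however large the support is. By Theorem \ref{main}, this memory disappears for the full potential. It is destroyed by deflections which are too small to contribute to $Q$.
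\end{rmk}

The second theorem shows that infinite range alone is not enough. Let $\mathbb P$ be the normalized Liouville measure on the surface $\{\frac12|\dot x|^2+W_\eps=\frac12\}$ over the torus $\R^d/\cL$.

\begin{thm}\label{channel}
Let $d=2$ and $U(r)=r^{-1/s}$ with $0<s<\frac12$. There are $c,C>0$ such that, for all small $\eps$,
\[
\mathbb P\Big(\sup_{t\in\R}|V^\eps(t)-V^\eps(0)|\le C\eps^{2/(1+2s)}\Big)\ge c .
\]
\end{thm}

The Boltzmann process has $V(t)\ne V(0)$ almost surely for $t>0$, so it is not the limit in this case. In the plane, the linear Boltzmann equation thus fails for hard spheres, holds for exponential tails, and fails again for these power tails.

\begin{rmk}[Scope]
Theorem \ref{main} gives no rate and does not cover attractive potentials. The restriction $d\le3$ comes from Lemma \ref{three}. Theorem \ref{channel} does not identify the limit for inverse powers.
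\end{rmk}

\subsection{Main difficulties}

\subsubsection{A hard-sphere limit inside the tail.}
The work of Hu--Jang--Yao--Zhou \cite{HJYZ} quantifies the limit found in \cite{JKNV}. By estimating the integral \eqref{angle} together with its derivative, they show that $r^{-1/s}$ scatters like a hard sphere up to an error of order $s$ concentrated at grazing angles. We use their form of this integral, and a similar picture appears here.

Near $r=R$, a screened potential resembles an inverse power with $s=U/(R|U'|)\sim1/R$. The lattice seen along a free flight changes when the direction changes by about $\eps^d$, which is the deflection at impact parameter $R\approx d\log(1/\eps)$. As far as the lattice is concerned, each scatterer is therefore a sphere of radius $\eps R$ with a soft layer of relative width about $s$. A particle meets about $R^m$ such spheres per unit of kinetic time, and almost all of these meetings are macroscopically invisible.

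\subsubsection{Focusing in the soft layer.}
Collisions inside the sphere are strongly expanding, as in the anti-integrable limit \cite{AA}. Collisions in the layer can refocus a beam. They do occur on the kinetic time scale, and for $d=3$ we have to allow consecutive pairs of them. We exclude three in a row by the geometry of numbers, and we exclude near-perfect focusing by derivative estimates for $\theta$.

\subsubsection{Molecular chaos without randomness.}
We construct a nearly measure preserving map which turns the outgoing velocity and keeps the macroscopic past. Its Jacobian is computed by a determinant identity of Hill type \cite{BT}. As in Hopf's argument \cite{Hop}, the past then decouples from the lattice ahead. Visible collisions form a vanishing fraction of all collisions, so we prove only a lower bound for their rate. The upper bound follows from conservation of mass, a device that goes back to \cite{Gal}.

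\subsection{Outline of the paper}
Section \ref{sec2} describes typical sequences of collisions. Theorem \ref{main} is proved in Section \ref{sec3}, and Theorem \ref{channel} in Section \ref{sec4}.

\section{Estimates of the scattering map and of the collision sequence}\label{sec2}

In Sections \ref{sec2} and \ref{sec3}, $U$ is screened and $\eps$ is small. Until the last step of Section \ref{sec3} the energy is $\frac12$, so $\theta=\theta(|b|)$. Put
\[
L=\log\frac1\eps,\qquad w=(\log L)^2,\qquad R=dL+w,\qquad \rho=\eps R,\qquad \delta=\frac{2w}{R}.
\]
We write $O_*(a)$ for a quantity bounded by $L^Ca$, with $C$ independent of $\eps$. Note that $e^{w}$ exceeds every power of $L$, while $e^w=\eps^{-o(1)}$. The volume of the unit ball of $\R^m$ is denoted by $\omega$, and $\dd v$ is the uniform probability on the unit sphere.

\begin{lem}\label{theta}
The function $\theta$ is real analytic on $[0,\infty)$, and $0<\theta<\pi$ on $(0,\infty)$. For $0\le i\le3$,
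\[
\theta^{(i)}(b)\sim(-1)^i\sqrt{2\pi b}\;U(b)\qquad\text{as }b\to\infty .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{theta}]
The number $r_0$ is a simple root of $r^2(1-2U(r))=b^2$, so it is analytic in $b\ge0$. The radicand in \eqref{angle} is $1-z$ times a function which is bounded away from zero and analytic in $b$, uniformly in $z$. Hence $\theta$ is analytic, and $\theta<\pi$ for $b>0$.

Following Firsov \cite{Fir}, use the increasing variable $u=r\sqrt{1-2U(r)}$ and set $\tau(u)=\log(r/u)=-\frac12\log(1-2U(r))$. Then \eqref{angle} becomes
\[
\theta(b)=\pi-2b\int_b^\infty\frac{u^{-1}+\tau'(u)}{\sqrt{u^2-b^2}}\dd u=-2b\int_0^\infty\tau'(b\cosh t)\dd t>0 .
\]
By \eqref{screened} and Cauchy's estimates, $\tau^{(i)}(u)\sim(-1)^iU(u)$ for each $i$. Differentiate under the integral and use $\int_0^\infty e^{-b(\cosh t-1)}\dd t\sim\sqrt{\pi/(2b)}$.
\end{proof}

Relative to a scatterer $c$, an oriented line is described by $(v,\beta)$, where $|v|=1$, $\beta\in v^\perp$, and $c+\rho\beta$ lies on the line. Thus $b=R\beta$. The scattering map rotates $v$ and $\beta$ by the angle $\theta(|b|)$ in their common plane, and it preserves $\dd v\dd\beta$.

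We describe a variation of the line by $(q,p)$, where $q$ is the projection of $\mathrm d\beta$ on $v^\perp$ and $p=\rho^{-d}\mathrm dv$. Identify the incoming and outgoing spaces $v^\perp$ by the above rotation. For the components along $\beta$ and normal to the plane of scattering, differentiation gives
\[
q_1'=q_1,\quad p_1'=p_1-k_1q_1,\qquad
q_2'=\cos\theta\,q_2-\rho^d|\beta|\sin\theta\,p_2,\quad p_2'=\cos\theta\,p_2+k_2q_2,
\]
where
\[
k_1=-R\rho^{-d}\theta'(|b|),\qquad k_2=R\rho^{-d}\,\frac{\sin\theta(|b|)}{|b|}.
\]
For $d=2$ the second components are omitted. Equivalently,
\begin{equation}\label{coll}
\binom{q'}{p'}=\begin{pmatrix}J&0\\K&J^{-1}\end{pmatrix}\begin{pmatrix}I&-E\\0&I\end{pmatrix}\binom qp,
\end{equation}
with $J=\diag(1,\cos\theta)$, $K=K(\beta)=\diag(-k_1,k_2)$ and $E=\diag(0,\rho^d|\beta|\tan\theta)$.

By Lemma \ref{theta}, the set $Z=\{0\}\cup\{\theta'=0\}\cup\{\cos\theta=0\}$ is finite, and the zeros of $\theta'$, $\sin\theta$, $\cos\theta$ have finite order. So if $|b|\le R$ and $\operatorname{dist}(|b|,Z)\ge L^{-6}$, then
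\begin{equation}\label{Kbound}
J^{-1}=O_*(1),\quad E=O(\eps),\quad K=O_*(e^{dL-|b|}),\quad K^{-1}=O_*(e^{|b|-dL}).
\end{equation}
The logarithmic derivatives of $k_1,k_2$ are $O_*(1)$ there, and so is the condition number of $K$. Hence
\begin{equation}\label{Klip}
K(\tilde\beta)K(\beta)^{-1}=I+O_*(|\tilde\beta-\beta|)\qquad\text{for }|\tilde\beta-\beta|\le e^{-w/4}.
\end{equation}

Next we recall what is needed about lattices. Let $\mu$ be the invariant probability on the space of unimodular lattices $\Lambda\subset\R\times\R^m$. For $|\beta|<1$, the \emph{target} is the point $(\xi,y)\in\Lambda$ with $|y-\beta|<1$ and the smallest $\xi>0$. By convexity it is a primitive vector. We put $\beta^+=\beta-y$, and we call $[0,\xi]\times\overline{B(\beta,1)}$ the \emph{tube}. The following facts are known.

\begin{itemize}
\item[(F1)] The expected number of nonzero points of $\Lambda$ in a Borel set $D$ is $|D|$. For $d=3$, the expected number of linearly independent pairs in $D_1\times D_2$ is $|D_1||D_2|$ (Siegel \cite{Sie}, Rogers \cite{Rog}).
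\item[(F2)] The probability that $\Lambda$ misses $D$ is at most $C/|D|$ (Athreya--Margulis \cite{AM}). In particular $\mu(\xi>\ell)\le C/\ell$ for every $\beta$.
\item[(F3)] For fixed $\beta$, the pair $(\xi,\beta^+)$ has a density $\Phi(\xi,\beta,\beta^+)$. Uniformly in $\beta,\beta^+$, it is bounded below by a positive constant for small $\xi$, and $\Phi\le C\xi^{-4/3}$ if $d=3$. If $\beta$ is uniform in the unit ball, the mean of $\xi$ is $1/\omega$ (Marklof--Str\"ombergsson \cite[Section 4]{MS10}, \cite[Section 1]{MS11b}).
\item[(F4)] The group of shears $(\xi,y)\mapsto(\xi,y+\xi h)$, $h\in\R^m$, acts ergodically (Moore \cite{Moo}).
\end{itemize}

Given $v$, take a frame $\Omega\in SO(d)$ with $\Omega e_1=v$, use it to identify $v^\perp$ with $\R^m$, and put
\[
\Lambda_\Omega=a_\rho\Omega^{-1}\cL,\qquad a_\rho=\diag(\rho^m,\rho^{-1},\dots,\rho^{-1}).
\]
This defines the target, the tube, $\xi$ and $\beta^+$ of a line $(v,\beta)$.

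\begin{lem}\label{equi}
Let $\Omega$ be uniform on $SO(d)$. Then $(\Omega,\Lambda_\Omega)$ converges in law to $\dd\Omega\otimes\mu$. Moreover, for some $c>0$, one can couple $\Lambda_\Omega$ with a lattice $\Lambda^*$ of law $\mu$ so that, with probability at least $1-\eps^c$, one has $\Lambda_\Omega=g\Lambda^*$ with $\|g-I\|\le\eps^c$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{equi}]
This is the usual thickening argument \cite{EM}. Let $P$ be an independent upper triangular unimodular matrix whose law is a smooth bump at scale $\sigma$ around $I$. By the Iwasawa decomposition, $P\Omega^{-1}\cL$ has a smooth density with Sobolev norms $O(\sigma^{-C})$. Also $a_\rho Pa_\rho^{-1}=I+O(\sigma)$.

By exponential mixing \cite[Section 3]{KM}, correlations of smooth functions under $a_\rho$ are bounded by $\rho^{c_0}$ times the product of their Sobolev norms of a fixed order. Apply this to the above density and to a mollified indicator function. For every Borel set $\mathcal A$ of lattices we get
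\[
\operatorname{Prob}(\Lambda_\Omega\in\mathcal A)\le\mu\{g\Lambda:\Lambda\in\mathcal A,\ \|g-I\|\le C\sigma\}+C\rho^{c_0}\sigma^{-C}.
\]
Take for $\sigma$ a small power of $\eps$. Strassen's theorem \cite{Str} gives the coupling. The same argument applies when $\Omega$ has any fixed smooth density, which gives the joint convergence.
\end{proof}

We now return to \eqref{newton}. Let $r_1$ be a quarter of the minimal distance in $\cL$. A \emph{collision} is an exit from a ball $B(c,r_1)$, $c\in\cL$, along a tangent line $z=(v,\beta)$ with $|\beta|<1$. Its \emph{incoming data} $(v^-,\beta^-)$ are defined as the preimage of $(v,\beta)$ under the scattering map.

Let $\Sigma$ be the set of collisions modulo $\cL$, let $\cT$ be the return map, and let $\nu$ be the normalized Liouville flux through $\Sigma$. Then $\cT$ preserves $\nu$, and
\[
\dd\nu=(1+O(e^{-c/\eps}))\,\omega^{-1}\dd v\dd\beta .
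\]
Under $\mathbb P$, collisions occur at rate $(1+o(1))\omega\rho^m$ in microscopic time, that is, at rate $(1+o(1))\omega R^m$ in kinetic time.

A collision is \emph{$n$-regular} if the following conditions hold.
\begin{itemize}
\item[(i)] All nonzero vectors of $\Lambda_\Omega$ are longer than $L^{-n}$, and $L^{-n}<\xi<L^n$.
\item[(ii)] The only points of $\Lambda_\Omega$ within $L^{-2n}$ of the tube are $0$ and the target, and $|\beta^+|<1-L^{-2n}$.
\item[(iii)] $\operatorname{dist}(|b|,Z\cup\{R\})>L^{-n}$.
\end{itemize}

\begin{lem}\label{flight}
The collisions which are not $5$-regular have $\nu$-measure $O(L^{-5})$. If $z=(v,\beta)$ is $6$-regular, then $\cT z$ takes place at the target, after a microscopic time $\rho^{-m}\xi+O(1)$. Its incoming data are
\[
v^-=v+O_*(\rho^de^{-w}),\qquad \beta^-=\beta^++O_*(e^{-w}).
\]
In the variables $(q,p)$, the differential of the map from $z$ to these data is
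\begin{equation}\label{free}
\begin{pmatrix}I&\xi I\\0&I\end{pmatrix}+O_*(e^{-w}).
\end{equation}
\end{lem}

Here and below, the spaces orthogonal to two nearby directions are identified by the smallest rotation.

\begin{proof}[Proof of Lemma \ref{flight}]
Condition (iii) fails with probability $O(L^{-5})$. By (F2) and Lemma \ref{equi}, so does the condition $\xi<L^5$. Any other failure produces a nonzero lattice vector in one of the sets
\[
\{|\xi'|\le L^{-5},\ |y|\le3\},\qquad\{0\le\xi'\le2L^5,\ ||y-\beta|-1|\le L^{-10}\}.
\]
(For a point near the far end of the tube, subtract the target.) Both sets have volume $O(L^{-5})$, so (F1) and Lemma \ref{equi} prove the first claim.

Let $z$ be $6$-regular. Consider the motion until it enters the ball of radius $r_1$ around the target, for as long as it stays within $\frac12\rho L^{-12}$ of the line $z$. By (ii), all other scatterers are at distance at least $\rho$. By (i), only $O_*(1)$ of them come within $3\rho$. Since $e^{-R}=\eps^de^{-w}$,
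\begin{equation}\label{tail}
\int|\nabla^iW_\eps|\dd x_1=O_*\big(\eps^{1-i}e^{-R}+\eps^{-m-i}e^{-3R}\big)=O_*(\eps^{d+1-i}e^{-w}),\qquad i=1,2,
\end{equation}
where $x_1$ is the coordinate along $v$. In the variables $\xi'=\rho^mx_1$, $y=x_\perp/\rho$, $u=\rho^{-d}\dot x_\perp$, the equations of motion are
\[
\frac{\mathrm dy}{\mathrm d\xi'}=\frac u{\dot x_1},\qquad
\frac{\mathrm du}{\mathrm d\xi'}=-\frac{\rho^{-m-d}\nabla_\perp W_\eps}{\dot x_1},\qquad
\dot x_1=\sqrt{1-2W_\eps-\rho^{2d}|u|^2}.
\]
Here $\dot x_1=1+O_*(\eps^d)$ in $C^1$ with respect to $(y,u)$. By \eqref{tail}, the right side of the second equation and its $(y,u)$-derivatives have integral $O_*(e^{-w})$. Gronwall's lemma shows that the flow is $O_*(e^{-w})$-close in $C^1$ to free motion. In particular the trajectory does stay near the line.

It remains to cross the last ball. For one scatterer, in units of $\eps$,
\[
\tfrac12\tfrac{\mathrm d^2}{\mathrm dt^2}|x|^2=1-2U-|x|U'\ge c>0 .
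\]
So orbits escape at a linear rate, and by \eqref{screened} the first two derivatives of the flow grow at most polynomially in time. The field of the other scatterers inside the ball, and the field of the target outside it, are $O(e^{-c/\eps})$ with their derivatives. Hence the crossing takes time $O(1)$, and the tangent line at entry agrees with $(v^-,\beta^-)$ up to an exponentially small error in $C^1$.
\end{proof}

A collision is \emph{strong} if $|b|\le dL-w$, and \emph{weak} otherwise. Weak collisions form the layer $|\beta|>1-\delta$, which has probability $O(\delta)$. We write $z_j=\cT^jz_0$, and $c_j$ for the scatterer of $z_j$.

\begin{lem}\label{three}
The $\nu$-probability that $z_{-1},z_0,z_1$ are all weak is $O(L^{-m-1/9})$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{three}]
We may assume that the three collisions are $5$-regular. Choose the frame of $z_0$ uniformly, so that $\beta\in\R^m$ is independent of $\Lambda_\Omega$. All lattice points used below have norm $O_*(e^w)$. By Lemma \ref{equi}, we may therefore compute with $\mu$, at the cost of moving these points by $\eps^{c/2}$.

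If $d=2$, then (F1) and (F2) bound the probability that $z_0,z_1$ are weak by $C\delta(\delta\ell+\ell^{-1})$. With $\ell=\delta^{-1/2}$ this is $C\delta^{3/2}$, which suffices.

Let $d=3$ and $\ell=\delta^{-3/8}$. By (F3), the probability that $z_0,z_1$ are weak and joined by a flight with $\xi>\ell$ is at most $C\delta^2\ell^{-1/3}$. By invariance the same holds for $z_{-1},z_0$.

Suppose that both flights are shorter than $\ell$. In the coordinates of $\Lambda_\Omega$, the incoming line of $z_0$ is $y=(1-\kappa\xi')\beta+O(\eps)$, where $\kappa=\rho^{-3}\tan\theta/|\beta|\ge0$ depends only on $\beta$. So $c_1-c_0$ and $c_0-c_{-1}$ give primitive vectors in
\begin{align*}
D_1&=\{0<\xi'<2\ell,\ ||y-\beta|-1|\le3\delta\},\\
D_2&=\{0<\xi'<2\ell,\ ||y+(1+\kappa\xi')\beta|-1|\le3\delta\},
\end{align*}
respectively. These vectors are either linearly independent or equal. We have $|D_i|\le C\delta\ell$. For each $\xi'$, the sections of $D_1$ and $D_2$ are annuli of radius one and width $6\delta$ whose centers are at least one apart. They meet in a set of area $O(\delta^{3/2})$. By (F1), the total probability is at most
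\[
C\delta^2\ell^{-1/3}+C\delta\big(\delta^2\ell^2+\delta^{3/2}\ell\big)\le C\delta^{17/8}=O(L^{-2-1/9}).\qedhere
\]
\end{proof}

A \emph{cluster} is a maximal run of weak collisions. Put $\xi_j=\rho^m|c_{j+1}-c_j|$; for a regular collision this differs from $\xi$ by $O(\eps)$. Let $K_j$ be the matrix $K$ of $z_j$. To the clusters $\{j\}$ and $\{j,j+1\}$ we attach, respectively, the matrices
\[
M=A_j,\qquad M=\begin{pmatrix}A_j&-\xi_j^{-1}I\\-\xi_j^{-1}I&A_{j+1}\end{pmatrix},\qquad\text{where }A_j=K_j+(\xi_{j-1}^{-1}+\xi_j^{-1})I .
\]

\begin{lem}\label{nofocus}
There is a constant $C_0$ such that the following event has $\nu$-probability $O(L^{-3})$: the collision $z_0$ begins a cluster of length at most two with $\|M^{-1}\|>L^{C_0}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{nofocus}]
We may assume that $z_{-1},\dots,z_2$ are $5$-regular. In the weak layer, Lemma \ref{theta} gives, for derivatives in $r=|b|$,
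\begin{equation}\label{kk}
k_i>0,\qquad k_i'\sim-k_i,\qquad k_i''\sim k_i,\qquad k_1\sim rk_2 .
\end{equation}

\textbf{Step 1}: \emph{Fixing the scatterers.}
The vector $c=c_1-c_0$ takes $O_*(\rho^{-dm})$ values. Given $c$, parametrize the line $z_0$ by the points $c_0+\rho y_0$ and $c_1+\rho y_1$, with $y_i\in c^\perp$, through which it passes. In these variables $\nu$ has density $O_*(\rho^{dm})$. By Lemma \ref{flight}, $y_0$ and $y_1$ equal the two impact vectors $\beta$ up to $O_*(e^{-w})$.

By (i), the rescaled lattice in the direction of $c$ has no nonzero vector shorter than $L^{-C}$. Fix a constant $B$. If $z_0$ is weak with $k_1\le L^B$, then its deflection is $O_*(\rho^d)$. So $c_{-1}-c_0$ lies in a ball of radius $O_*(1)$ of this lattice, and takes $O_*(1)$ values. The same holds for $c_2-c_1$ if $z_1$ is weak with $k_1\le L^B$. In these situations we may therefore fix the scatterers and estimate Lebesgue measure in $(y_0,y_1)$, losing only a factor $L^{C(B)}$.

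\textbf{Step 2}: \emph{One weak collision.}
The eigenvalues of $A_0$ are $a-k_1$ and $a+k_2$, where $a=\xi_{-1}^{-1}+\xi_0^{-1}\in[L^{-5},3L^5]$. If $|a-k_1|\le L^{-C_1}$ with $C_1\ge6$, then $L^{-6}\le k_1\le L^6$. By \eqref{kk}, for fixed $a$ this confines $r$ to an interval of length $O(L^{6-C_1})$. Apply Step 1 with $B=6$ and take $C_1$ large. Outside probability $L^{-3}$, a weak collision $z_0$ has $\|A_0^{-1}\|\le L^{C_1}$. By invariance the same holds for $z_1$.

\textbf{Step 3}: \emph{Two weak collisions.}
Let $B=C_1+14$. If one of the collisions has $k_1\ge L^B$, then its matrix $A_i$ satisfies $\|A_i^{-1}\|\le L^{2-B}$. The Schur complement formula and Step 2 give $M^{-1}=O_*(1)$. If both have $k_1\le L^{-B}$, then $M\ge\frac12L^{-5}I$.

In the remaining case both have $k_1\le L^B$, and one of them, say $z_1$, has $k_1\ge L^{-B}$. The entries of $M$ are $O_*(1)$, so it suffices to bound $|\det M|$ from below. Replacing the impact vectors by $y_0,y_1$ changes $\det M$ by $O_*(e^{-w})$. After this replacement,
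\[
\det M=\det A_0\cdot\det(K(y_1)+S),\qquad|\det A_0|\ge L^{-C},
\]
where the symmetric matrix $S$ depends only on $y_0$ and the scatterers. By Step 1, it is enough to prove that, uniformly in $S$ and for small $\sigma$,
\begin{equation}\label{sublevel}
\big|\{y_1\text{ in the layer}:\ k_1\ge\tfrac12L^{-B},\ |\det(K(y_1)+S)|\le\sigma\}\big|=O_*(\sigma^{1/4}),
\end{equation}
and then to take for $\sigma$ a large negative power of $L$.

For $d=2$, \eqref{sublevel} follows directly from \eqref{kk}. For $d=3$, let $\varphi$ be the polar angle of $y_1$. Then
\[
\det(K+S)=F_0(r)+F_1(r)\cos(2\varphi-\varphi_0),\qquad F_0=\det S-\tfrac12(k_1-k_2)\operatorname{tr}S-k_1k_2 .
\]
Use $u=k_1-k_2$ as a variable in place of $r$. By \eqref{kk}, $u'\sim-u$ and $u''\sim u$, so
\[
-\frac{\mathrm d^2F_0}{\mathrm du^2}=\frac{(k_1k_2)''u'-(k_1k_2)'u''}{(u')^3}\sim\frac{2k_1k_2}{u^2}\sim\frac2r .
\]
Hence $|F_0|\le\sigma^{1/2}$ on a set of $u$, and so of $r$, of measure $O_*(\sigma^{1/4})$. If $|F_0|>\sigma^{1/2}$, the inequality $|\det(K+S)|\le\sigma$ forces $|F_1|\ge\frac12\sigma^{1/2}$. It then holds on a set of $\varphi$ of measure $O(\sigma^{1/4})$. This proves \eqref{sublevel}.
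\end{proof}

\section{Convergence to the linear Boltzmann equation}\label{sec3}

A \emph{past observable} is a function on the energy surface of the form
\[
G=\Gamma\big((X^\eps(-t)-X^\eps(0))_{0\le t\le T}\big),
\]
where $T$ and the Lipschitz map $\Gamma:C([0,T];\R^d)\to[0,1]$ do not depend on $\eps$. If $G$ is a past observable, so is $1-G$. Since the speed is at most one, $G$ changes by $O(t)$ along the flow in kinetic time $t$.

\begin{lem}\label{slide}
There is a set $\cG\subset\Sigma$ of $5$-regular collisions, with $\nu(\cG)\to1$, such that for each skew-symmetric matrix $A$ with $\|A\|\le2$ there is a map $S_A:\cG\to\Sigma$ satisfying
\begin{gather}
S_A(v,\beta)=\big(e^{\rho^dA}v,\ \beta+O(e^{-w/3})\big),\qquad G\circ S_A=G+o(1),\label{slide1}\\
\int_\Sigma F\dd\nu\ge(1-o(1))\int_\cG F\circ S_A\dd\nu\qquad\text{for all measurable }F\ge0.\label{slide2}
\end{gather}
Here $G$ is any past observable, and the errors are uniform in $A$, in $F$ and on $\cG$.
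\end{lem}

\begin{proof}[Proof of Lemma \ref{slide}]
\textbf{Step 1}: \emph{The good set.}
Let $N=\lceil L^{m+1/10}\rceil$. Denote the present collision by $z_N$ and its predecessors by $z_0,\dots,z_{N-1}$. We put $z_N$ in $\cG$ if
\begin{itemize}
\item all the $z_j$ are $5$-regular, and $z_1,z_N$ are strong;
\item every cluster between $z_1$ and $z_N$ has length at most two and satisfies $\|M^{-1}\|\le L^{C_0}$;
\item at least half of the $\xi_j$ exceed $L^{-1/20}$.
\end{itemize}
The first two conditions hold with probability $1-o(1)$ by Lemmas \ref{flight}--\ref{nofocus} and the invariance of $\nu$. So does the third, by Markov's inequality, since $\nu(\xi\le2L^{-1/20})\to0$. The third condition ensures that the $N$ flights last a kinetic time at least $cL^{1/20}$.

\textbf{Step 2}: \emph{The linearized boundary value problem.}
Let $c_0+\rho y_0$ be the point where the line $z_0$ meets $c_0+(c_1-c_0)^\perp$, and put $\Pi(z_N)=(y_0,v_N)$. Consider a variation of the trajectory with $\mathrm dy_0=0$. Write $(q_j,p_j)$ and $(q_j',p_j')$ for its incoming and outgoing components at $z_j$. Then $q_0'=O(\eps)p_0'$.

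We absorb this term, and the last matrix in \eqref{coll}, into the error in \eqref{free}. This changes each $q_j$ by $O(\eps)p_j$. The equations become
\[
q_0'=0,\qquad q_j'=J_jq_j,\qquad p_j'=J_j^{-1}p_j+K_jq_j\qquad(1\le j\le N).
\]
By \eqref{free}, for $0\le j<N$ both $p_j'$ and $p_{j+1}$ have the form
\[
\xi_j^{-1}(q_{j+1}-q_j')+O_*(e^{-w})q_{j+1}+O_*(e^{-w})q_j' .
\]
Eliminating them gives a block tridiagonal system
\[
H\mathbf q=(0,\dots,0,p_N'),\qquad\mathbf q=(q_1,\dots,q_N),\qquad H_{j,j+1}=-\xi_j^{-1}I+O_*(e^{-w}).
\]

Let $D$ be the block diagonal matrix with a block $K_j$ for each strong collision and a block $M$ for each cluster. All blocks of $H-D$ are $O_*(1)$. Those with two weak indices are $O_*(e^{-w})$, because $J=I+O(\eps)$ in the layer. For strong $j$, \eqref{Kbound} gives $K_j^{-1}=O_*(e^{-w})$. Therefore, in the norm
\[
\|\mathbf q\|=\max\Big\{\max_{j\text{ weak}}|q_j|,\ e^{w/2}\max_{j\text{ strong}}|q_j|\Big\},
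\]
we have $\|D^{-1}H-I\|=O_*(e^{-w/2})$. So $H$ is invertible, and $\Pi$ is a local diffeomorphism. Since $z_N$ is strong, we also obtain
\begin{equation}\label{small}
\text{all }q_j,\,q_j',\,p_j,\,p_j'\text{ other than }p_N'\text{ are }O_*(e^{-w/2})|p_N'| .
\end{equation}

The size of $H$ is $O_*(1)$, so $\det H=(1+o(1))\det D$. Deleting the last block row and the first block column of $H$ leaves a block triangular matrix. Jacobi's formula for complementary minors thus gives
\[
|\det(H^{-1})_{1N}|=|\det H|^{-1}\prod_{j=1}^{N-1}|\det H_{j,j+1}| .
\]
Now $p_0'=(\xi_0^{-1}I+O_*(e^{-w}))q_1$, and by invariance $\dd\nu=(1+o(1))\omega^{-1}\dd y_0\dd v_0$. It follows that, in the coordinates $\Pi$,
\begin{equation}\label{density}
\dd\nu=\frac{1+o(1)}{\omega\,|\det D|\prod_{j=0}^{N-1}\xi_j^{m}}\dd y_0\dd v_N .
\end{equation}

\textbf{Step 3}: \emph{Construction of $S_A$.}
Consider the open set of collisions near which the $N$ predecessors vary smoothly and $\Pi$ is a local diffeomorphism. On this set, define a vector field by $\dot y_0=0$, $\dot v_N=\rho^dAv_N$. Follow it from a point of $\cG$, keeping the labels ``strong'' and ``weak'' of the starting point.

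Suppose that, up to some time $t\le1$, the integrals of the quantities in \eqref{small} are at most $e^{-w/3}$. Then $z_0,\dots,z_{N-1}$ remain $6$-regular with the same targets, so the $c_j$ and $\xi_j$ do not change. The bounds \eqref{Kbound} persist for all $j\le N$.

For a cluster, $\diag(K_j)=M+O_*(1)$, and hence $\diag(K_j)M^{-1}=O_*(1)$. Together with \eqref{Klip}, this shows that each block of $D$ is multiplied on the left by $I+O_*(e^{-w/3})$. So Step 2 remains valid, and \eqref{small} improves the assumed bound to $O_*(e^{-w/2})$. By continuity the integral curve exists up to time one. Let $S_A$ be the time-one map.

This map is injective, by uniqueness for ordinary differential equations. In the coordinates $\Pi$ it is a rotation of $v_N$, and it changes the density \eqref{density} by a factor $1+o(1)$. This proves \eqref{slide2} and the first part of \eqref{slide1}. The two past trajectories meet the same scatterers, at microscopic times differing by $O(N)$, during a kinetic time which tends to infinity. This proves the second part of \eqref{slide1}.
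\end{proof}

The next lemma is Boltzmann's hypothesis of molecular chaos for the visible collisions.

\begin{lem}\label{chaos}
Let $G$ be a past observable. Let $\chi(v,b)$ be continuous with compact support, and let $\bar\chi$ be a continuous function on $\R^d$ equal to $\int_{v^\perp}\chi(v,b)\dd b$ for $|v|=1$. Then
\[
\omega R^m\int_\Sigma G\,\chi(v^-,R\beta^-)\dd\nu-\E\big[G\,\bar\chi(V^\eps(0))\big]\longrightarrow0 .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{chaos}]
We may assume $\chi,\bar\chi\ge0$, and it suffices to argue along subsequences. Give each collision a uniformly random frame. By Lemma \ref{equi}, the law of $(\Omega,\beta,\Lambda_\Omega)$ under $\nu$ tends to $\lambda=\dd\Omega\otimes\omega^{-1}\dd\beta\otimes\mu$. Along a subsequence, the image of $G\dd\nu$ tends to $g\dd\lambda$ with $0\le g\le1$. The functions $\xi$ and $\beta^+$ are continuous $\lambda$-almost everywhere.

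\textbf{Step 1}: \emph{$g$ does not depend on $\Lambda$.}
Replacing $\Omega$ by $e^{\rho^dA}\Omega$ multiplies $\Lambda_\Omega$ by $\exp(-\rho^da_\rho\Omega^{-1}A\Omega a_\rho^{-1})$. This matrix converges to the shear with $h=-\Omega^{-1}Av$. By Lemma \ref{slide}, the measure $g\dd\lambda$ dominates its image under this shear. The two measures have the same mass, so they are equal. Let $A$ run through a countable dense set and apply (F4). We find that $g$ is independent of $\Lambda$. Since the frame is uniform, $g=g(v,\beta)$.

\textbf{Step 2}: \emph{$g$ does not depend on $\beta$.}
In $\nu$-probability, the kinetic duration $R^{-m}\xi$ of a flight and the deflection $\theta(R|\beta^+|)$ at its end tend to zero. By Lemma \ref{flight}, it follows that $G\circ\cT-G\to0$ and $\cT(v,\beta)-(v,\beta^+)\to0$ in probability. The invariance of $\nu$ gives, for continuous $\psi$,
\[
\int g(v,\beta)\psi(v,\beta)\dd\lambda=\int g(v,\beta)\psi(v,\beta^+)\dd\lambda .
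\]
Thus, for almost every $v$, the measure $g(v,\beta)\dd\beta$ is invariant for the Markov kernel $\int\Phi(\xi,\beta,\beta^+)\dd\xi$. Taking $G=1$ shows that $\dd\beta$ is invariant as well. By (F3) the kernel is bounded below, so it has only one invariant probability. Hence $g=g(v)$.

\textbf{Step 3}: \emph{The average over the energy surface.}
Integrate over the flights that start at $5$-regular collisions with $\xi\le\ell$. On such a flight, $G$ and the velocity are constant up to $o(1)$, except during a microscopic time $O(1)$. Therefore
\[
\liminf\E[G\bar\chi(V^\eps(0))]\ge\omega\int\xi\,\mathbf 1_{\xi\le\ell}\,g\bar\chi\dd\lambda .
\]
By (F3), the right side tends to $\int g\bar\chi\dd v$ as $\ell\to\infty$. The same bound holds for $1-G$ and $1-g$, and $\E[\bar\chi(V^\eps(0))]\to\int\bar\chi\dd v$. We conclude that
\begin{equation}\label{bulk}
\E[G\bar\chi(V^\eps(0))]\longrightarrow\int g\bar\chi\dd v .
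\end{equation}

\textbf{Step 4}: \emph{The visible collisions.}
Fix a small $\alpha>0$. Let $\mathcal E$ be the event that $|\beta^+|\le\alpha-\alpha^2$, that $\alpha\le\xi\le\alpha^{-1/2}$, and that the only lattice points within $2\alpha$ of the tube are $0$ and the target.

The reversal $(v,\beta)\mapsto(-v,\beta^+)$ of a straight flight preserves $\dd v\dd\beta$ and the tube, and it exchanges $\beta$ and $\beta^+$. For each fixed $\beta$, the last two conditions fail with $\mu$-probability $O(\alpha^{1/2})$. This follows from (F1) and (F2), as in Lemma \ref{flight}. Consequently
\[
\lambda(\mathcal E)=\alpha^m\big(1+O(\alpha^{1/2})\big).
\]
Under $\lambda$, the event $\mathcal E$ has negligible boundary and is independent of $v$.

Let $\Sigma_c$ be the set of collisions at the origin whose target is $c\in\cL$, and suppose that it meets $\mathcal E$. For $h\in c^\perp$ with $|h|\le\alpha$, choose a skew-symmetric $A$ with $\rho^mAc=-h$ and $\|A\|\le2$. If $z\in\mathcal E\cap\cG\cap\Sigma_c$, then $S_Az$ is $6$-regular and belongs to $\Sigma_c$. By Lemmas \ref{flight} and \ref{slide}, the collision $\cT S_Az$ satisfies
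\[
v^-=v+o(1),\qquad R\beta^-=R(\beta^+-h)+o(1),\qquad G(\cT S_Az)=G(z)+o(1),
\]
where $v,\beta^+$ refer to $z$.

Apply \eqref{slide2} to $F=\mathbf 1_{\Sigma_c}\cdot[G\chi(v^-,R\beta^-)]\circ\cT$, average over $h$, and sum over $c$. Since $|\beta^+|\le\alpha-\alpha^2$, the average of $\chi$ over $h$ equals $(\omega\alpha^mR^m)^{-1}(\bar\chi(v)+o(1))$. Thus
\[
\liminf\,\omega R^m\int G\chi(v^-,R\beta^-)\dd\nu\ge\alpha^{-m}\lambda(\mathcal E)\int g\bar\chi\dd v .
\]
Let $\alpha\to0$, and use the same bound for $1-G$. For $G=1$ the left side converges to $\int\bar\chi\dd v$, because scattering preserves $\dd v\dd\beta$. So for general $G$ it converges to $\int g\bar\chi\dd v$. With \eqref{bulk}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In the first three steps we work under the invariant measure $\mathbb P$.

\textbf{Step 1}: \emph{Reduction to a sum over collisions.}
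The position has a bounded density on the torus and stays at distance at least $c\eps$ from $\cL$. So $\E|\nabla W_\eps|\le C\eps^m$, and
\begin{equation}\label{cont}
\E|V^\eps(t)-V^\eps(t')|\le C|t-t'| .
\end{equation}
Fix a large $n$. In the same way, the times spent farther than $(n-1)\eps$ from $\cL$ contribute at most $Ce^{-n/2}|t-t'|$ to the expected variation of $V^\eps$.

Let $\phi$ be a homogeneous harmonic polynomial, and put
\[
\chi(v,b)=\zeta(|b|)\big(\phi(v')-\phi(v)\big),
\]
where $\zeta$ is a continuous cutoff equal to $1$ on $[0,n]$ and to $0$ beyond $n+1$. Since $U$ is repulsive, every approach closer than $(n-1)\eps$ ends in a collision with $|b|\le n$. Such a passage is in progress at a given time with probability $o(1)$. Hence, for fixed $t_0<t$,
\begin{equation}\label{jumps}
\E\Big|\phi(V^\eps(t))-\phi(V^\eps(t_0))-\sum_{\text{collisions in }[t_0,t]}\chi(v^-,R\beta^-)\Big|\le Ce^{-n/2}+o(1).
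\end{equation}

\textbf{Step 2}: \emph{Evolution of spherical harmonics.}
By rotation invariance, on the unit sphere we have $Q\phi=-\gamma\phi$ and $\bar\chi=-\gamma_n\phi$, where $\gamma_n\to\gamma$.

Let $Y$ be a Lipschitz functional of $(X^\eps(t')-X^\eps(0))_{-1\le t'\le t_0}$ with values in $[0,1]$. For $t'\ge t_0$, it is a past observable $G_{t'}$ of the state at time $t'$. By stationarity, the expectation of $Y$ times the sum in \eqref{jumps} equals
\[
(1+o(1))\int_{t_0}^t\omega R^m\int_\Sigma G_{t'}\,\chi(v^-,R\beta^-)\dd\nu\dd t' .
\]
The integrand in $t'$ is bounded uniformly in $\eps$. Apply Lemma \ref{chaos}, and then let $n\to\infty$. The function $u^\eps(t)=\E[Y\phi(V^\eps(t))]$ satisfies
\[
u^\eps(t)=u^\eps(t_0)-\gamma\int_{t_0}^tu^\eps(t')\dd t'+o(1).
\]
By \eqref{cont} the error is locally uniform in $t$. Therefore
\begin{equation}\label{markov}
\E\big[Y\phi(V^\eps(t))\big]-e^{-\gamma(t-t_0)}\,\E\big[Y\phi(V^\eps(t_0))\big]\longrightarrow0 .
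\end{equation}

\textbf{Step 3}: \emph{Finite-dimensional distributions.}
By \eqref{cont}, $V^\eps(t')$ is approximated in $L^1$ by backward difference quotients of $X^\eps$, uniformly in $\eps$. So \eqref{markov} also holds when $Y$ is a polynomial in finitely many $V^\eps(t_i)$ with $0\le t_i\le t_0$.

Spherical harmonics span a dense subspace of the continuous functions on the sphere, and the law of each $V^\eps(t)$ tends to $\dd v$. By induction on the number of times, the finite-dimensional distributions of $V^\eps$ converge to those of the stationary process with generator $Q$. By \eqref{cont}, Riemann sums give joint convergence with the increments of $X^\eps$. These paths are uniformly Lipschitz, hence tight.

\textbf{Step 4}: \emph{General initial data.}
The conclusion of Step 3 holds at every positive energy, since a change of the unit of time multiplies $U$ by a constant. By approximation in $L^1$, we may assume that $f_{\rm in}$ is continuous with compact support in $\{v\neq0\}$.

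The increments of the trajectory depend only on $v$ and on $x$ modulo $\cL$. Replace $X^\eps(0)$ by a uniform point $X_0$ of the same cell of $\eps^m\cL$. Up to $o(1)$ in total variation, $(X_0,x\bmod\cL,v)$ then has density $f_{\rm in}(X_0,v)$. The set $\{W_\eps>1\}$ has vanishing measure and can be discarded.

Decompose Lebesgue measure in $(x,v)$ into the Liouville measures of the energy surfaces. Their masses are locally bounded and converge to those of free motion. On each surface apply Step 3 with the continuous weight $f_{\rm in}(X_0,V^\eps(0))$. Dominated convergence completes the proof.
\end{proof}

\section{Channeling for inverse power potentials}\label{sec4}

Channeling along a fixed crystal plane is classical \cite{DEG}, and so are elliptic islands in softened billiards \cite{TR}. The point here is that the channels of all rational directions, up to a height depending on $\eps$, together fill a proportion of phase space which does not tend to zero.

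\begin{proof}[Proof of Theorem \ref{channel}]
Put $p=1/s>2$. Let $c\in\cL$ be primitive, and set $\ell=|c|\ge1$ and $h^2=\eps^p\ell^{p+2}$. Take the first axis along $c$, and write
\[
x_1=\ell t,\qquad x_2=y/\ell,\qquad \dot x_2=h\ell^{-2}u .
\]
The scatterers lie on the rows $y\in\mathbb Z$, with period one in $t$. With $t$ as independent variable, the motion in the strip $0<y<1$ is the $1$-periodic Hamiltonian system
\[
\frac{\mathrm dy}{\mathrm dt}=\frac{hu}{\dot x_1},\qquad
\frac{\mathrm du}{\mathrm dt}=-\frac{h\,\partial_y\widetilde W}{\dot x_1},\qquad
\widetilde W=\ell^2\sum_{(t_0,k)}\big(\ell^4(t-t_0)^2+(y-k)^2\big)^{-p/2},
\]
where the sum runs over the scatterers.

Let $(y,u)$ range over a compact subset of $(0,1)\times\R$. There $W_\eps=h^2\ell^{-4}\widetilde W=O(h^2\ell^{-2})$, so $\dot x_1=1+O(h^2\ell^{-2})$, with all derivatives in $(y,u)$. Moreover $\int_0^1\sup_y|\partial_y^i\widetilde W|\dd t\le C_i$, and
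\[
\int_0^1\widetilde W\dd t=W_*(y):=C_p\sum_{k\in\mathbb Z}|y-k|^{1-p},\qquad C_p=\int_\R(1+t^2)^{-p/2}\dd t .
\]
Hence the period map is area preserving, and it differs from the time-$h$ flow of $\frac12u^2+W_*(y)$ by $O(h^2)$ in every $C^i$, uniformly in $c$ and $\eps$.

The function $W_*$ is strictly convex on $(0,1)$ and tends to infinity at both ends. The orbits of the averaged flow are therefore closed, and their period tends to zero at high energy. So there is an annulus on which the frequency has a n
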